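\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\speed}{speed}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\ga{\gamma}
\def\om{\omega}
\def\eps{\epsilon}
\def\cP{\mathcal P}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cS{\mathcal S}
\def\cT{\mathcal T}

\title{Hausdorff dimension of non-conical limit sets along curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

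\begin{document}

\begin{abstract}
Let $\Ga$ be a finitely generated, geometrically infinite Kleinian group whose quotient has injectivity radius bounded away from zero. We prove that every $C^1$ arc in the sphere at infinity either misses the nonconical limit set of $\Ga$ or meets it in a set of Hausdorff dimension one. For groups of the first kind, the only arcs which miss it come from closed totally geodesic surfaces. In contrast, the limit points which escape at linear speed have length zero on every rectifiable curve. The main tool is a measure rigidity theorem for actions of $\mathrm{SO}(n,1)$ whose orbits grow subexponentially.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga$ be a Kleinian group, i.e. a discrete group of isometries of $\H^n$; our groups are torsion-free and preserve orientation. A point of the limit set $\La(\Ga)\subset S^{n-1}$ is \emph{conical} if the geodesic rays asymptotic to it keep returning to some compact subset of $M=\H^n/\Ga$, and \emph{nonconical} otherwise. This divides $\La(\Ga)$ into two sets, $\La_c(\Ga)$ and $\La_{nc}(\Ga)$. For nonelementary $\Ga$, the Hausdorff dimension of the first is the critical exponent \cite{BJ1}. The second is countable when $\Ga$ is geometrically finite.

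Kapovich and Liu \cite{KL} studied the size of $\La_{nc}(\Ga)$ for geometrically infinite groups. For such Fuchsian groups its dimension is $1$ if $\La(\Ga)=S^1$ \cite{FM}, but it can be $0$ in general \cite{KL}. For finitely generated subgroups of $\Isom(\H^3)$ with injectivity radius bounded below, Bishop and Jones \cite{BJ2} obtained dimension $2$ when $\La(\Ga)\neq S^2$, and Kapovich and Liu obtained positive dimension when $\Ga$ is not free. Mj and Yang then removed all these restrictions.

\begin{theorem}\cite{MY}\label{thm:MY}
If $\Ga<\Isom(\H^3)$ is finitely generated and geometrically infinite, then $\dim\La_{nc}(\Ga)=2$.
\end{theorem}

Thus the size of $\La_{nc}(\Ga)$ in the sphere is known. This says nothing about its size on a \emph{given} curve, even a round circle, since slicing theorems apply only to typical curves. In finite volume, such questions are the geometric form of Diophantine approximation on manifolds \cite{KM,Be}. There, bounded geodesics have dimension one on every $C^1$ curve \cite{Ar}, and the evolution of smooth curves under the geodesic flow is governed by Ratner's theorems \cite{Sh}. In infinite volume, McMullen, Mohammadi and Oh \cite{MMO} proved rigidity theorems for circles under certain convex-cocompact groups. Here we treat the geometrically infinite groups of \cite{BJ2,KL}.

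A \emph{$C^1$ arc} is the image of an injective $C^1$ map of $[0,1]$ with nowhere vanishing derivative. For an end $e$ of $M$, let $\La(e)\subset\La_{nc}(\Ga)$ be the set of limit points whose rays exit $e$. Our main results are the following.

\begin{theorem}\label{thm:arcs}
Suppose that $\Ga<\Isom(\H^3)$ is finitely generated and that the injectivity radius of $M=\H^3/\Ga$ is bounded away from $0$. Let $e$ be a geometrically infinite end of $M$, and let $\sigma\subset S^2$ be a $C^1$ arc containing a point of $\La(e)$. Then
$$\dim(\sigma\cap\La(e))=\dim(\sigma\cap\La_c(\Ga))=1.$$
In particular, on every $C^1$ arc the set $\La_{nc}(\Ga)$ is either empty or of Hausdorff dimension one.
\end{theorem}

\begin{cor}\label{cor:first}
Suppose, in addition, that $\La(\Ga)=S^2$. Then every $C^1$ arc $\sigma$ satisfies $\dim(\sigma\cap\La_c(\Ga))=1$. It also satisfies $\dim(\sigma\cap\La_{nc}(\Ga))=1$, unless it lies on the boundary circle of a plane covering a closed totally geodesic surface in $M$.
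\end{cor}

The exception is necessary, since such circles consist of conical points. It never occurs for free groups or for doubly degenerate surface groups.

The next theorem goes in the opposite direction and holds in all dimensions. It concerns the \emph{narrow} ends of \cite{KL}, those quasiisometric to a half-line; the ends in Theorem \ref{thm:arcs} are narrow. Let $E$ be an isolating neighborhood of such an end. For $\xi\in S^{n-1}$, let $\rho$ be the projection to $M$ of a geodesic ray asymptotic to $\xi$, and set
$$\speed(\xi)=\limsup_{t\to\infty}\frac{d(\rho(t),M\setminus E)}{t}.$$

\begin{theorem}\label{thm:speed}
Let $e$ be a narrow end of a hyperbolic $n$-manifold, $n\ge3$, with injectivity radius bounded away from $0$ on $E$. For every $\beta>0$ there is $c>0$ such that every $C^1$ arc $\sigma\subset S^{n-1}$ satisfies
$$\dim\{\xi\in\sigma:\speed(\xi)\ge\beta\}\le1-c.$$
Hence the points of positive speed have length zero on every rectifiable curve.
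\end{theorem}

The points of $\La(e)$ which we construct for Theorem \ref{thm:arcs} have positive speed. So on each arc meeting $\La(e)$, the points of speed at least $\beta$ have dimension less than one, and this dimension tends to one as $\beta\to0$.

Both theorems rest on a rigidity theorem for measures. Let $G=\Isom^+(\H^n)$, $n\ge 3$, let $H\cong\PSL_2(\R)$ be the subgroup acting on a geodesic plane, and let $AU<H$ be its upper triangular subgroup.

\begin{theorem}\label{thm:rigid}
Suppose that $G$ acts continuously on a compact metrizable space $X$, with discrete stabilizers and with subexponential growth (Definition \ref{def:growth}). Then every $AU$-invariant Borel probability measure on $X$ is $H$-invariant.
\end{theorem}

When $X$ is the quotient of $G$ by a cocompact lattice $\Ga_0$, this is due to Ratner and Mozes \cite{Ra,Mo}. The growth hypothesis cannot be dropped: on $(\Ga_0\backslash G)\times S^{n-1}$, the product of Haar measure with a suitable point mass is invariant under $AU$ but not under $H$.

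\begin{remark}
Suppose that $\Ga$ in Theorem \ref{thm:arcs} is a singly degenerate surface group. Then $\La(\Ga)$ is a dendrite \cite{Mi}, and its cut points are nonconical because they have several Cannon--Thurston preimages \cite{JKLO}. So the theorem applies to every $C^1$ Jordan curve separating $\La(\Ga)$. Some smoothness is needed in the theorem, since open arcs of this dendrite contain no conical points.
\end{remark}

\begin{remark}
Unlike Theorem \ref{thm:MY}, our proofs need the lower bound on the injectivity radius. We do not know whether it can be removed, nor whether all of $\La_{nc}(\Ga)$ has length zero on every rectifiable curve.
\end{remark}

Here is an outline of the proofs. The geometric limits of a narrow end form a compact $G$-space of linear growth. Magnifying an arc near its typical points produces $AU$-invariant measures on this space. By Theorem \ref{thm:rigid} they are invariant under time reversal, so rays aimed at the arc have no drift along the end. This gives Theorem \ref{thm:speed}. In dimension three, we use Cannon--Thurston maps to show that such rays can also be steered up or down the end at a definite rate. Since there is no drift to overcome, steering takes a negligible fraction of the time, and Theorem \ref{thm:arcs} follows by a Cantor set construction in the spirit of \cite{BJ1,FM}.

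The proof of Theorem \ref{thm:rigid} uses Ratner's shearing argument \cite{Ra} and the entropy argument of Ledrappier--Young and Margulis--Tomanov \cite{LY,MT}. In a homogeneous space, the latter starts from the equality of the entropies of a map and of its inverse. We need this symmetry for entropy measured \emph{along the $G$-orbits}, and we derive it from subexponential growth. Kaimanovich \cite{Ka} used growth in a related way for Brownian motion on foliations.

\section{Background}

\subsection{Hyperbolic spaces}

We use the model $\H^n=\R^{n-1}\times\R_+$ with base-point $o=(0,1)$. For $z\in\R^{n-1}$ and $t\in\R$, let $u_z$ be the translation by $z$ and $a_t$ the dilation by $e^{-t}$. Let $v_z$ be the conjugate of $u_z$ by the inversion in the unit sphere. Then
$$u_za_to=(z,e^{-t}),\qquad a_t^{-1}u_za_t=u_{e^tz},\qquad a_t^{-1}v_za_t=v_{e^{-t}z}.$$
We identify $\R$ with the first coordinate axis of $\R^{n-1}$, and set $A=\{a_t\}$, $U=\{u_s:s\in\R\}$. The group $H$ is generated by the elements $u_s,v_s$ with $s\in\R$. Every element of $G$ fixing the ideal point $0$ has the form $v_cb$, where $b$ centralizes $A$.

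Given $c\in\R^{n-1}$, identify a plane containing $\R$ and $c$ with $\C$. The elements $u_z,v_z$, $z\in\C$, generate a copy of $\PSL_2(\C)$, in which, for real $t$,
$$u_{-t}v_cu_t=\begin{pmatrix}1-\bar ct&-\bar ct^2\\ \bar c&1+\bar ct\end{pmatrix}.$$
Therefore, uniformly for bounded real $\theta$,
\begin{equation}\label{eq:shear}
\lim_{R\to\infty}u_{-\theta R}\,v_{c/R^2}\,u_{\theta R}=u_{-\theta^2\bar c}.
\end{equation}

Fix a left-invariant Riemannian metric on $G$ for which $g\mapsto go$ is $1$-Lipschitz. Let $B_r$ be the closed ball of radius $r$ about the identity. Actions on abstract spaces are written on the right.

\begin{definition}\label{def:growth}
An action of $G$ on $X$ has \emph{subexponential growth} if there is a function $N(R)=e^{o(R)}$ such that every set $xB_R$, $x\in X$, can be covered by $N(R)$ sets of the form $yB_1$, $y\in X$.
\end{definition}

The radius $1$ can be replaced by any positive number.

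\subsection{Entropy}

For a measurable partition $\mathcal A$ of a standard probability space $(X,\mu)$, let $\mathcal A(x)$ be the atom containing $x$ and $\mu_x^{\mathcal A}$ the conditional measure on it. Set
$$\Ent(\mathcal A\mid\mathcal A')=-\int\log\mu_x^{\mathcal A'}(\mathcal A(x))\,d\mu(x).$$
We use the following facts from \cite{Ro}. Conditional entropy satisfies the chain rule and decreases when $\mathcal A'$ is refined. It is at most $\log N$ if each atom of $\mathcal A'$ meets at most $N$ atoms of $\mathcal A$. If $\mathcal A'_k$ is an increasing sequence and $\Ent(\mathcal A\mid\mathcal A_1')<\infty$, then $\Ent(\mathcal A\mid\mathcal A_k')$ converges to $\Ent(\mathcal A\mid\bigvee_k\mathcal A'_k)$.

For Corollary \ref{cor:first} only, we also need:

\begin{theorem}\cite{Ra,Mo}\label{thm:ratner}
Let $G=\PSL_2(\C)$ and let $\Ga<G$ be discrete. Every $AU$-invariant probability measure on $\Ga\backslash G$ is $H$-invariant. Every ergodic $H$-invariant probability measure is the invariant measure on a closed orbit of $H$ or of $G$.
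\end{theorem}

\subsection{Narrow ends and their geometric limits}\label{sec:narrow}

Let $E$ be a closed isolating neighborhood, with compact boundary, of an end $e$ of $M=\H^n/\Ga$. The \emph{height} is the $1$-Lipschitz function $F(p)=d(p,M\setminus E)$; we denote its lift to $\H^n$ by the same letter. The end is \emph{narrow} if the level sets $\{F=D\}$, $D>0$, have diameter at most some constant $\kappa$. In this case
\begin{equation}\label{eq:narrow}
d(p,q)\le|F(p)-F(q)|+\kappa
\end{equation}
for all $p,q\in M$ of positive height, and $\La(e)$ is the set of all $\xi\in S^{n-1}$ such that $F\to\infty$ along the rays asymptotic to $\xi$; see \cite[\S2.7]{KL}.

Assume that $e$ is narrow and that the injectivity radius is bounded away from $0$ on $E$. Consider pairs $\om=(\Delta,f)$, where $\Delta<G$ is a closed subgroup and $f:\H^n\to\R$ is $1$-Lipschitz with $f(o)=0$. With the Chabauty topology and the topology of locally uniform convergence, they form a compact metrizable space. The group $G$ acts on it continuously by
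$$\om g=\big(g^{-1}\Delta g,\ f\circ g-f(go)\big).$$
Set $\om_0=(\Ga,F-F(o))$. Let $X_e$ be the set of limits of sequences $\om_0g_j$ with $F(g_jo)\to\infty$. It is compact and $G$-invariant.

\begin{lemma}\label{lem:Xe}
Let $(\Delta,f)\in X_e$. Then $\Delta$ is a Kleinian group with $\La(\Delta)=S^{n-1}$, and $f$ descends to a proper function on $\H^n/\Delta$ which is unbounded above and below. The action of $G$ on $X_e$ has discrete stabilizers and subexponential growth.
\end{lemma}

\proof The lower bound on the injectivity radius passes to the limit, so $\Delta$ is discrete and torsion-free. The function $f$ is $\Delta$-invariant, and \eqref{eq:narrow} passes to the limit, with $f$ in place of $F$, for all pairs of points of $\H^n/\Delta$. Hence $f$ is proper. By \eqref{eq:narrow}, the height can be raised or lowered by $L$ within distance $L+\kappa$ of any sufficiently high point. Thus $f$ takes all real values.

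For each $k\in\Z$ choose $g_k\in G$ with $f(g_ko)=k$. If $g\in B_R$, then $go$ is within distance $\kappa+1$ of $\Delta g_ko$ for some $|k|\le R+1$. As $\Delta$ fixes $\om=(\Delta,f)$, the set $\om B_R$ is covered by $O(R+1)$ sets $\om'B_1$, uniformly in $\om$. For the same reason $\H^n/\Delta$ has linear volume growth. So it contains no embedded half-space, and $\La(\Delta)=S^{n-1}$.

Finally, the identity component of the stabilizer of $\om$ centralizes $\Delta$. It therefore fixes a dense subset of $S^{n-1}$ and is trivial. \qed

\subsection{Ends of hyperbolic 3-manifolds}

Let $M$ and $e$ be as in Theorem \ref{thm:arcs}. By tameness \cite{Ag,CG} and \cite{Ca}, the end $e$ is simply degenerate and has a neighborhood $S\times[0,\infty)$, with $S$ a closed surface. By the bounded geometry model, this neighborhood is a union of blocks $S\times[k,k+1]$ which are uniformly bi-Lipschitz to a fixed product; see \cite{Mi} and \cite[\S4.1]{Mj2}, and \cite{Oh,Mj1} for compressible ends. This has the following standard consequence (see also \cite{BS}).

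\begin{theorem}\label{thm:limits}
The end $e$ is narrow, and every geometric limit of $(M,p_j)$, with $p_j$ exiting $e$, is homeomorphic to $S\times\R$.
\end{theorem}

Thus, for $(\Delta,f)\in X_e$, the group $\Delta\cong\pi_1(S)$ is doubly degenerate, with injectivity radius bounded away from $0$. Give $S$ a hyperbolic metric. The two ending laminations of $\Delta$ are minimal and have no closed leaves. Their lifts to $\H^2=\tilde S$ cut it into finite-sided ideal polygons.

\begin{theorem}[Minsky \cite{Mi}; see also \cite{Mj2}]\label{thm:CT}
Let $\phi:\H^2\to\H^3$ be the lift of a homotopy equivalence $S\to\H^3/\Delta$. Then $\phi$ extends to a continuous equivariant map of closed balls, which sends $S^1$ onto $S^2$. Two distinct points of $S^1$ have the same image if and only if they are the endpoints of a leaf, or vertices of a complementary polygon, of one of the lifted ending laminations.
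\end{theorem}

\section{Proofs of the main results}

\noindent\textbf{Proof of Theorem \ref{thm:rigid}}: Let $\mu$ be $AU$-invariant. By the Mautner phenomenon, $A$-invariant functions in $L^2(\mu)$ are $U$-invariant. So the $A$-ergodic components of $\mu$ are $AU$-invariant, and we may assume that $\mu$ is $A$-ergodic. Fix $\tau>0$ such that the map $Tx=xa$, $a=a_\tau$, is ergodic; all but countably many $\tau$ will do.

For almost every $x$, the averages over the segments $\{xu_t:0\le t\le R\}$ converge as $R\to\infty$ to a $U$-invariant measure $\mu_x$, and $\mu=\int\mu_x\,d\mu(x)$. Let $W_x\subset\R^{n-1}$ be the largest linear subspace such that $\mu_x$ is invariant under all $u_z$, $z\in W_x$. It depends measurably on $x$. Since $\mu_{Tx}=T_*\mu_x$, we have $W_{Tx}=W_x$. Thus $W_x$ is almost everywhere equal to a fixed subspace $W\supset\R$, and $\mu$ is invariant under $u_z$ for $z\in W$. Set $d=\dim W$. We will show that $\mu$ is invariant under $v_z$ for $z\in W$, which proves the theorem.

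\medskip
\noindent{\bf Step 1: Partitions.} There is $r_0>0$ such that $B_{r_0}$ contains no nontrivial subgroup, and no nontrivial element with a fixed point in $X$. Indeed, if $x_jg_j=x_j$ with $1\ne g_j\to1$, then limits of suitable powers of the $g_j$ show that a limit point of $(x_j)$ has nondiscrete stabilizer. Conjugating by powers of $a$, we see that the groups $\{u_z\}$ and $\{v_z\}$ act freely.

Choose $\delta\le r_0/2$ with $a^{-1}B_\delta a\subset B_{r_0}$. By compactness, every set $P\subset X$ of small enough diameter satisfies
\begin{equation}\label{eq:gap}
y\in\bar P,\quad yg\in\bar P,\quad g\in B_{r_0}\quad\Longrightarrow\quad g\in B_\delta.
\end{equation}
We choose a finite Borel partition $\cP$ of $X$ into such sets, with $\mu$-null boundaries, so that
\begin{equation}\label{eq:thin}
\sum_{k\ge0}\mu\{y:\ yv_z\notin\cP(y)\text{ for some }|z|\le e^{-k\tau}\}<\infty.
\end{equation}
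To do so, note that convolutions of continuous functions on $X$ with elements of $C_c^\infty(G)$ are dense in $C(X)$ and are Lipschitz along orbits. Finitely many of them define a map $\Phi:X\to\R^m$ under which the preimages of small cubes have small diameter. Let $\cP$ be the preimage of a fine cubical grid, translated at random. The expected measure of the set of points mapped within distance $r$ of a wall is $O(r)$. So almost every translate works.

Set $\cB(x)=\cP(x)\cap xB_{r_0}$. By \eqref{eq:gap}, this is the restriction to $\cP(x)$ of a closed equivalence relation on its closure. Hence $\cB$ is a measurable partition. Write
$$\cB_k=T^{-k}\cB,\qquad\cB_{[j,k]}=\cB_j\vee\dots\vee\cB_k,\qquad\cS=\bigvee_{k\ge0}\cB_k.$$
By induction on $j$, using \eqref{eq:gap} and the choice of $\delta$,
\begin{equation}\label{eq:bowen}
g\in B_{r_0},\quad xg\in\cB_{[0,k]}(x)\quad\Longrightarrow\quad a^{-j}ga^j\in B_\delta\ \text{ for }0\le j\le k.
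\end{equation}
By \eqref{eq:thin} and the Borel--Cantelli lemma, there is a measurable function $r$, positive almost everywhere, such that
\begin{equation}\label{eq:nbhd}
xv_z\in\cS(x)\quad\text{whenever }|z|<r(x).
\end{equation}

\medskip
\noindent{\bf Step 2: $\Ent(\cS\mid T^{-1}\cS)\ge d\tau$.} Let $\cC$ be the refinement of $\cB$ with atoms
$$\cC(x)=\cP(x)\cap\{xu_z:z\in W,\ u_z\in B_{r_0}\}.$$
Since $\mu$ is invariant under these $u_z$, almost every atom of $\cC$ has positive Lebesgue measure in the coordinate $z\in W$, and its conditional measure is normalized Lebesgue measure. By \eqref{eq:bowen}, the set $\cC(x)\cap\cB_{[0,k]}(x)$ has diameter $O(e^{-k\tau})$ in this coordinate. Fatou's lemma gives
\begin{equation}\label{eq:forward}
\liminf_{k\to\infty}\tfrac1k\Ent(\cB_{[0,k]}\mid\cB_0)\ge\liminf_{k\to\infty}\tfrac1k\Ent(\cB_{[0,k]}\mid\cC)\ge d\tau.
\end{equation}

We now reverse time. A set $yB_\delta$ meets at most $|\cP|$ atoms of $\cB$, and $T^k\cB(x)\subset xB_{O(k)}$. By subexponential growth, each atom of $\cB_0$ meets at most $e^{o(k)}$ atoms of $\cB_k$. Thus $\Ent(\cB_k\mid\cB_0)=o(k)$. Similarly $\Ent(\cB_0\mid\cB_1)<\infty$. By the chain rule and the invariance of $\mu$,
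\begin{align*}
\Ent(\cB_{[0,k]}\mid\cB_0)&=\Ent(\cB_k\mid\cB_0)+\Ent(\cB_{[0,k]}\mid\cB_0\vee\cB_k)\\
&\le o(k)+\Ent(\cB_{[0,k]}\mid\cB_k)\\
&=o(k)+\sum_{j=1}^k\Ent(\cB_0\mid\cB_{[1,j]}).
\end{align*}
The terms of the last sum converge to $\Ent(\cB_0\mid T^{-1}\cS)=\Ent(\cS\mid T^{-1}\cS)$. Comparing with \eqref{eq:forward} completes this step.

\medskip
\noindent{\bf Step 3: The atoms of $\cS$ lie in $W$-orbits.} By the theorems of Lusin and Egorov, there is a compact set $K$ with $\mu(K)>1/2$ on which $W_y=W$, the map $y\mapsto\mu_y$ is continuous, and the $U$-averages of every continuous function converge uniformly. Let $X'$ be the conull set of points whose forward $T$-orbit equidistributes with respect to $\mu$ and visits $K$ with frequency $\mu(K)$. Let $x,x'\in X'$ with $x'\in\cS(x)$, and write $x'=xg$ with $g\in B_\delta$. We claim that $g=v_c$ for some $c\in W$.

By \eqref{eq:bowen}, the elements $g_k=a^{-k}ga^k$, $k\ge0$, lie in $B_\delta$. Hence $g$ fixes $0$. So $g=v_cb$ with $b$ centralizing $A$, and $g_k\to b\in B_\delta$. Note that $T^kx'=(T^kx)g_k$.

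We first show that $b=1$. Both orbits equidistribute, so $b$ preserves $\mu$. Let $P\in\cP$ have positive measure. Suppose that the open set $\{y\in\operatorname{int}P:yb\notin\bar P\}$ has positive measure. Then $T^kx$ visits some compact subset of it infinitely often, and for some $k$ we get $T^kx\in P$ and $T^kx'\notin P$. This is impossible. Since $\mu(\partial P)=0$, it follows that almost every $y\in P$ satisfies $yb^j\in P$ for all $j\ge1$. If $b\ne1$, its first power outside $B_\delta$ lies in $B_{2\delta}\subset B_{r_0}$, contrary to \eqref{eq:gap}. Thus $g=v_c$.

Next, there are infinitely many $k$ for which both $x_k=T^kx$ and $x_k'=T^kx'$ lie in $K$. Along a subsequence, both converge to a point $y\in K$. With $R_k=e^{k\tau/2}$ we have $x_k'=x_kv_{c/R_k^2}$, so
$$x_k'u_t=x_ku_t\,\big(u_{-t}v_{c/R_k^2}u_t\big).$$
Fix $\varphi\in C(X)$ and $\theta,\eps>0$, and average $\varphi$ at these points over $t\in[\theta R_k,(\theta+\eps)R_k]$. On the left, the averages tend to $\int\varphi\,d\mu_y$. On the right, by \eqref{eq:shear}, they tend to $\int\varphi(\,\cdot\,u_{-\theta^2\bar c})\,d\mu_y$ up to an error which vanishes as $\eps\to0$. So $\mu_y$ is invariant under $u_{-\theta^2\bar c}$ for every $\theta>0$. Hence $\bar c\in W_y=W$. Since $c+\bar c\in\R\subset W$, we get $c\in W$, as claimed.

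\medskip
\noindent{\bf Step 4: Invariance.} Let
$$\cT(x)=\cS(x)\cap\{xv_z:z\in W,\ v_z\in B_{r_0}\},\qquad\cT_k=T^{-k}\cT\quad(k\in\Z).$$
The partitions $\cT_k$ become coarser as $k$ increases. By Step 3, $\cT$ agrees with $\cS$ on a conull set. So Step 2 and the chain rule give $\Ent(\cT\mid\cT_k)\ge kd\tau$ for $k\ge1$.

Each atom of $\cT_k$ carries Lebesgue measure in the coordinate $z\in W$. The function $V(x)=\Leb(\cT(x))$ is bounded, and it is positive almost everywhere by \eqref{eq:nbhd}. Fix $k\ge1$ and set
$$p(x)=\mu_x^{\cT_k}(\cT(x)),\qquad q(x)=\frac{\Leb(\cT(x))}{\Leb(\cT_k(x))}=e^{-kd\tau}\frac{V(x)}{V(T^kx)}.$$
Since $q\le1$, the coboundary $\log V\circ T^k-\log V$ is bounded below, and therefore it has integral zero. Thus
$$-\int\log q\,d\mu=kd\tau\le\Ent(\cT\mid\cT_k)=-\int\log p\,d\mu.$$
That is, $\int\log(q/p)\,d\mu\ge0$. On the other hand, summing over the atoms of $\cT$ within an atom of $\cT_k$ gives $\int(q/p)\,d\mu\le1$. By Jensen's inequality, $p=q$ almost everywhere.

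Applying $T^k$, we see that $\mu_x^{\cT}$ gives each atom of $\cT_{-k}$ in $\cT(x)$ its relative Lebesgue measure. These atoms have diameter $O(e^{-k\tau})$, so $\mu_x^{\cT}$ is normalized Lebesgue measure. The same then holds for every $\cT_k$.

Now fix $z\in W$. The map $x\mapsto xv_z$ is measure-preserving on the set $\{x:xv_z\in\cT_k(x)\}$. By \eqref{eq:nbhd}, for large $k$ this set contains $\{x:e^{k\tau}r(T^kx)>|z|\}$, whose measure tends to $1$. Hence $v_z$ preserves $\mu$. \qed

\bigskip
From now on, $e$ is a narrow end as in \S\ref{sec:narrow}. We first show that the height has no drift along geodesic planes.

\begin{lemma}\label{lem:drift}
As $t\to\infty$,
$$\sup_{(\Delta,f)\in X_e}\ \frac1t\int_0^1|f(u_sa_to)|\,ds\longrightarrow0.$$
\end{lemma}

\proof For $\om=(\Delta,f)$ set $c_t(\om)=f(a_to)$. This is a continuous cocycle over the action of $A$, and $|c_t|\le|t|$. Let $w\in H$ be the half-turn about $o$. Then $wa_to=a_{-t}o$, so
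$$c_t(\om w)=c_{-t}(\om)=-c_t(\om a_{-t}).$$
Hence $c_1$ has integral zero for every $H$-invariant probability measure.

Let $\mu$ be an $AU$-invariant probability measure on $X_e$. Its $A$-ergodic components are $AU$-invariant, and thus $H$-invariant by Lemma \ref{lem:Xe} and Theorem \ref{thm:rigid}. The ergodic theorem now gives
\begin{equation}\label{eq:zero}
\lim_{L\to\infty}\frac1L\int|c_L|\,d\mu=0.
\end{equation}

Suppose that the lemma fails, so that the expression in it is at least $\eps>0$ for some $\om_j=(\Delta_j,f_j)$ and $t_j\to\infty$. Let $\mu$ be a limit point of the distributions of $\om_ju_sa_t$, where $(s,t)$ is uniform in $[0,1]\times[0,t_j]$. It is $A$-invariant. It is also $U$-invariant, because $u_sa_tu_r=u_{s+e^{-t}r}a_t$. For fixed $L\ge1$, the function $t\mapsto f_j(u_sa_to)$ is $1$-Lipschitz, so
$$|f_j(u_sa_{t_j}o)|\le\frac1L\int_0^{t_j}|c_L(\om_ju_sa_t)|\,dt+O(L).$$
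Integrating in $s$, dividing by $t_j$ and passing to the limit, we get $\eps\le\frac1L\int|c_L|\,d\mu$ for every $L$. This contradicts \eqref{eq:zero}. \qed

\medskip
We now transfer this estimate to a $C^1$ arc. After a M\"obius change of coordinates, the arc is parameterized by $\sigma:[0,1]\to\R^{n-1}$. The parameterization is bi-Lipschitz, so dimensions can be computed in $[0,1]$. Choose rotations $O(s)$, continuous in $s$, which take the first basis vector to $\sigma'(s)/|\sigma'(s)|$. Let $g(s,t)\in G$ be the similarity
$$z\mapsto\sigma(s)+e^{-t}|\sigma'(s)|\,O(s)z.$$
Then $t\mapsto g(s,t)o$ is a unit speed geodesic asymptotic to $\sigma(s)$. Since $\sigma$ is $C^1$,
\begin{equation}\label{eq:zoom}
\lim_{t\to\infty}g(s,t)^{-1}g(s+e^{-t}s',\,t+t')=u_{s'}a_{t'},
\end{equation}
uniformly in $s$ and in bounded $(s',t')$ for which the left side is defined.

For a dyadic interval $J=[s,s+2^{-k}]$ of \emph{generation} $k$, set $g_J=g(s,k\log2)$ and $h(J)=F(g_Jo)$. Its \emph{descendants of order $m$} are its $2^m$ dyadic subintervals of generation $k+m$. We discard finitely many generations. Then, by \eqref{eq:zoom}, the values of $h$ on an interval and on either of its halves differ by at most $1$. Also,
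\begin{equation}\label{eq:track}
|F(g(s,t)o)-h(J)|\le2\qquad\text{for }s\in J,\quad k\log2\le t\le(k+1)\log2.
\end{equation}

Call $J$ \emph{$D$-admissible} if both its generation and $h(J)$ are at least $D$. Suppose that $J_j$ is $D_j$-admissible, with $D_j\to\infty$. Along a subsequence, $\om_0g_{J_j}$ converges to some $(\Delta,f)\in X_e$. Let $J_j'$ be the $i$-th descendant of $J_j$ of order $m$, where $0\le i<2^m$. Then \eqref{eq:zoom} gives
\begin{equation}\label{eq:transfer}
h(J_j')-h(J_j)\longrightarrow f(i2^{-m},2^{-m}).
\end{equation}

\begin{lemma}\label{lem:mean}
Let $\eps>0$, and let $m$ be sufficiently large in terms of $\eps$ and $e$. Then there is $D$ such that, for every $D$-admissible $J$, the mean of $|h(J')-h(J)|$ over the descendants $J'$ of order $m$ is at most $\eps m$.
\end{lemma}

\proof For $(\Delta,f)\in X_e$, the mean of $|f(i2^{-m},2^{-m})|$ over $i$ differs by at most $1$ from $\int_0^1|f(s,2^{-m})|\,ds$. By Lemma \ref{lem:drift}, for large $m$ this mean is at most $\eps m/2$ on all of $X_e$. A sequence of counterexamples with $D\to\infty$ would therefore contradict \eqref{eq:transfer}. \qed

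\medskip
\noindent\textbf{Proof of Theorem \ref{thm:speed}}: We may assume that $\beta\le1$. Set $\eps=\beta/10$, and take integers $m,D$ as in Lemma \ref{lem:mean}. Let $\hat h=\max(h,D+m)$. For $J$ of generation at least $D$, consider $Y=\hat h(J')-\hat h(J)$ as a function of the descendant $J'$ of order $m$. Then $|Y|\le m$, and the mean of $|Y|$ is at most $\eps m$. This follows from the lemma if $h(J)\ge D$, while $Y=0$ if $h(J)<D$. Since $e^x\le1+x+x^2$ for $|x|\le1$, the mean of $e^{\eps Y/m}$ is at most $e^{2\eps^2}$.

By iteration and Markov's inequality, the proportion of intervals of generation $D+jm$ with $h\ge3\eps mj$ is $O(e^{-\eps^2j})$. If $\speed(\sigma(s))\ge\beta$, then by \eqref{eq:track} the point $s$ lies in such an interval for infinitely many $j$, because $3\eps<\beta\log2$. Hence these points form a set of dimension at most $1-\eps^2/(m\log2)$.

Finally, a rectifiable curve is covered, up to a set of length zero, by countably many $C^1$ arcs. \qed

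\bigskip
For the rest of the paper $n=3$, and $M,e$ are as in Theorem \ref{thm:arcs}. The next lemma is what allows us to steer.

\begin{lemma}\label{lem:half}
For every $(\Delta,f)\in X_e$, the function $f$ is unbounded above and below on every geodesic half-plane in $\H^3$.
\end{lemma}

\proof By Lemma \ref{lem:Xe} and Theorem \ref{thm:limits}, $f$ tends to $+\infty$ at one end of $\H^3/\Delta\cong S\times\R$ and to $-\infty$ at the other. A homotopy equivalence $S\to\H^3/\Delta$ can be placed arbitrarily far out in either end. So it suffices to show that every half-plane $Q$ meets $\Sigma=\phi(\H^2)$, for any $\phi$ as in Theorem \ref{thm:CT}. Suppose that $Q\cap\Sigma=\emptyset$.

Let $\Pi$ be the plane containing $Q$ and $C$ its boundary circle. Let $D^+,D^-$ be the two closed discs bounded by $C$. In the interior of the ideal arc of $Q$, choose a point $\xi$ which is not fixed by any nontrivial element of $\Delta$. Choose a neighborhood $\Omega$ of $\xi$ in $\H^3\cup S^2$ with $\Omega\cap\Pi\subset Q$.

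Each $\theta\in\phi^{-1}(\xi)$ has an open neighborhood $N_\theta$ in $\H^2\cup S^1$ such that $N_\theta\cap\H^2$ is connected and $\phi(N_\theta)\subset\Omega$. The set $\phi(N_\theta\cap\H^2)$ misses $\Pi$, so it lies on one side of $\Pi$. Accordingly, $\phi(N_\theta\cap S^1)$ lies in $D^+$ or in $D^-$, and we give $\theta$ the corresponding sign. Both signs occur, since $\phi(S^1)=S^2$ and $\xi$ is a limit of interior points of each disc. In particular, the connected set $\Sigma$ meets $\Pi$.

By Theorem \ref{thm:CT}, two points of $\phi^{-1}(\xi)$ are joined by a finite chain of leaves with endpoints in $\phi^{-1}(\xi)$. So some leaf $\ell$ of a lifted ending lamination has endpoints $\theta^+,\theta^-\in\phi^{-1}(\xi)$ of opposite signs. Let $\mathcal U$ be the set of leaves of this lamination with one endpoint in $N_{\theta^+}$ and the other in $N_{\theta^-}$. It is an open neighborhood of $\ell$. The two endpoints of a leaf in $\mathcal U$ have the same image under $\phi$, and \emph{this image lies in $D^+\cap D^-=C$.}

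The lamination is minimal and has no closed leaves. So there are distinct elements $\ga_j\in\Delta$ with $\ga_j\ell\in\mathcal U$ and $\ga_j\ell\to\ell$. The points $\ga_j\xi$ are distinct, lie in $C$, and converge to $\xi$. For fixed $k$ and all large $j$ we have $\ga_k\ga_j\ell\in\mathcal U$, and hence $\ga_k(\ga_j\xi)\in C$. Thus the circles $\ga_kC$ and $C$ have infinitely many common points, and $\ga_k\Pi=\Pi$.

Take $p\in\Sigma\cap\Pi$. Since $\ga_j\xi\to\xi$, the convergence property of $\Delta$ shows that, along a subsequence, either $\ga_jp\to\xi$ or $\ga_j^{-1}p\to\xi$. These points belong to $\Sigma\cap\Pi$. Eventually they belong to $\Omega$, and hence to $Q$. This is a contradiction. \qed

\begin{lemma}\label{lem:steer}
There are $m_0$ and $D_0$ such that every $D_0$-admissible interval $J$ has descendants $J^+,J^-$ of order at most $m_0$ with
$$h(J^+)\ge h(J)+1,\qquad h(J^-)\le h(J)-1.$$
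\end{lemma}

\proof Otherwise, for one of the two signs and for every $j$, some $j$-admissible interval has no such descendant of order at most $j$. By \eqref{eq:transfer}, we obtain $(\Delta,f)\in X_e$ such that $f$ is bounded above, or bounded below, on the set of all points $(i2^{-m},2^{-m})$ with $0\le i<2^m$. The half-plane with ideal arc $[0,1]$ lies in a metric neighborhood of this set. This contradicts Lemma \ref{lem:half}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:arcs}}: Since $\sigma$ meets $\La(e)$, the function $h$ is unbounded by \eqref{eq:track}. This is all that we will use. As each generation is finite, there are $D$-admissible intervals for every $D$.

Fix $\eps>0$. Take a large $m$ and $D\ge D_0$ as in Lemma \ref{lem:mean}, and set
$$k=\lceil3\eps m\rceil,\qquad L=m+km_0.$$
Let $J$ be $(D+L)$-admissible. All its descendants of order at most $L$ are $D$-admissible. By Lemma \ref{lem:mean}, we can select $2^{m-1}$ descendants $J'$ of order $m$ with $|h(J')-h(J)|\le2\eps m$. Starting from each of them, apply Lemma \ref{lem:steer} $k$ times with the sign $+$. We obtain $2^{m-1}$ descendants $J''$ of $J$, with disjoint interiors and of order at most $L$, such that
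$$h(J)+\eps m\le h(J'')\le h(J)+L.$$
Call this an \emph{upward step}. Using the sign $-$, we get a \emph{downward step}, with $h(J)-L\le h(J'')\le h(J)-\eps m$.

Fix a $(D+2L)$-admissible interval $J_0$. We build two nested families of intervals starting from $J_0$.

In the first family, we always take the upward step. The height grows at least linearly along each branch. By \eqref{eq:track}, the limiting Cantor set is mapped by $\sigma$ into $\La(e)$, and its points have positive speed.

In the second family, we take the upward step at $J$ if $h(J)\le h(J_0)$, and the downward step otherwise. By induction, every interval of the family satisfies $|h(J)-h(J_0)|\le L$, so the construction can always be continued. By \eqref{eq:track}, the rays to the limiting Cantor set project to bounded subsets of $M$. So this Cantor set is mapped into $\La_c(\Ga)$.

In both families, the $j$-th stage consists of $2^{(m-1)j}$ intervals with disjoint interiors, each of length at least $2^{-Lj}|J_0|$. Give them equal masses. Then any interval of length $2^{-Lj}|J_0|$ has mass at most $3\cdot2^{-(m-1)j}$. By the mass distribution principle, both Cantor sets have dimension at least
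$$\frac{m-1}{L}\ge\frac{m-1}{m+(3\eps m+1)m_0}.$$
The constant $m_0$ depends on neither $\eps$ nor $m$. Letting $m\to\infty$ and then $\eps\to0$ gives dimension one.

The last assertion follows because $M$ has no cusps, so that $\La_{nc}(\Ga)$ is the union of the sets $\La(e)$ over the geometrically infinite ends. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor:first}}: The manifold $M$ has finitely many ends, all geometrically infinite. If the function $h$ attached to one of them is unbounded, the preceding proof gives both conclusions. Otherwise, the points $g(s,t)o$, $t\ge0$, project into a compact set $K\subset M$. We show that $\sigma$ then lies on the boundary of a plane covering a closed surface.

Let $Y$ be the set of $\Ga g\in\Ga\backslash G$ such that the plane $gHo$ projects into $K$. It is compact and $H$-invariant. We claim that $Y$ is a finite union of compact $H$-orbits. The argument is the classical one of Margulis; compare \cite{MMO}.

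Let $Y'$ be the set of $y\in Y$ such that $y\exp(w_j)\in Y$ for some sequence of nonzero $w_j\to0$ in $i\,\mathfrak{sl}_2(\R)$. It corresponds to the set of accumulation points of a closed subset of $G/H$, so it is compact and $H$-invariant. If $Y'=\emptyset$, then every $H$-orbit in $Y$ is open in $Y$, and the claim follows.

Suppose that $Y'\neq\emptyset$. Since $AU$ is amenable, $Y'$ carries an $AU$-invariant probability measure. By Theorem \ref{thm:ratner}, it contains a compact orbit $yH$. With $w_j$ as above, we have
$$yu_t\exp(\Ad(u_{-t})w_j)\in Y\qquad\text{for all }t\in\R.$$
If the polynomial $t\mapsto\Ad(u_{-t})w_j$ is constant for some $j$, then $\exp(w_j)=u_{ib}$ for a real $b\ne0$. Otherwise, let $t_j>0$ be the first time at which it has norm $1$. Then $t_j\to\infty$, so its derivative at $t_j$ tends to $0$. Hence every limit point of $\Ad(u_{-t_j})w_j$ is a unit vector fixed by $\Ad(U)$. In either case, $y'u_{ib}\in Y$ for some $y'\in yH$ and some real $b\ne0$.

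By Hedlund's theorem, $y'U$ is dense in $yH$. Thus $yHu_{ib}\subset Y$. Conjugating by $A$, we get $yu_{ibr}\in Y$ for all $r>0$. The corresponding planes fill an open half-space of $\H^3$. As $\La(\Ga)=S^2$, the $\Ga$-translates of this half-space cover $\H^3$. So $M=K$, which is absurd. This proves the claim.

Let $I\subset(0,1)$ be a compact interval. By \eqref{eq:zoom}, every limit point of $\Ga g(s,t)$, with $s\in I$ and $t\to\infty$, lies in $Y$. So for large $t_0$ the connected set $g(I\times[t_0,\infty))$ projects into a thin tubular neighborhood of $Y$. It therefore lies in the tubular neighborhood of a single coset $g_0H$, with $\Ga g_0H\subset Y$ compact. The rays to $\sigma(I)$ stay within bounded distance of the plane $g_0Ho$, so $\sigma(I)$ lies on its boundary circle. Since $I$ is arbitrary, so does $\sigma$. Every point of this circle is conical, which completes the proof. \qed

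\begin{thebibliography}{JKLO}

\bibitem[Ag]{Ag} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[Ar]{Ar} C. S. Aravinda, \emph{Bounded geodesics and Hausdorff dimension}, Math. Proc. Cambridge Philos. Soc. 116 (1994).

\bibitem[Be]{Be} V. Beresnevich, \emph{Badly approximable points on manifolds}, Invent. Math. 202 (2015).

\bibitem[BS]{BS} I. Biringer, J. Souto, \emph{Thick hyperbolic 3-manifolds with bounded rank}, arXiv:1708.01774.

\bibitem[BJ1]{BJ1} C. Bishop, P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).

\bibitem[BJ2]{BJ2} C. Bishop, P. Jones, \emph{The law of the iterated logarithm for Kleinian groups}, Contemp. Math. 211 (1997).

\bibitem[CG]{CG} D. Calegari, D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Ca]{Ca} R. Canary, \emph{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993).

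\bibitem[FM]{FM} J. L. Fern\'andez, M. V. Meli\'an, \emph{Escaping geodesics of Riemannian surfaces}, Acta Math. 187 (2001).

\bibitem[JKLO]{JKLO} W. Jeon, I. Kapovich, C. Leininger, K. Ohshika, \emph{Conical limit points and the Cannon--Thurston map}, Conform. Geom. Dyn. 20 (2016).

\bibitem[Ka]{Ka} V. Kaimanovich, \emph{Brownian motion on foliations: entropy, invariant measures, mixing}, Funct. Anal. Appl. 22 (1988).

\bibitem[KL]{KL} M. Kapovich, B. Liu, \emph{Hausdorff dimension of non-conical limit sets}, Trans. Amer. Math. Soc. 373 (2020). Section numbers refer to the 2019 preprint.

\bibitem[KM]{KM} D. Kleinbock, G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms, I}, Ann. of Math. 122 (1985).

\bibitem[MT]{MT} G. Margulis, G. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).

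\bibitem[MMO]{MMO} C. McMullen, A. Mohammadi, H. Oh, \emph{Geodesic planes in hyperbolic 3-manifolds}, Invent. Math. 209 (2017).

\bibitem[Mi]{Mi} Y. Minsky, \emph{On rigidity, limit sets, and end invariants of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 7 (1994).

\bibitem[Mj1]{Mj1} M. Mj, \emph{Cannon--Thurston maps for Kleinian groups}, Forum Math. Pi 5 (2017).

\bibitem[Mj2]{Mj2} M. Mj, \emph{Cannon--Thurston maps}, Proceedings of the ICM 2018; arXiv:1712.00760.

\bibitem[MY]{MY} M. Mj, W. Yang, \emph{Hausdorff dimension of non-conical and Myrberg limit sets}, arXiv:2506.04955.

\bibitem[Mo]{Mo} S. Mozes, \emph{Epimorphic subgroups and invariant measures}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Oh]{Oh} K. Ohshika, \emph{Rigidity and topological conjugates of topologically tame Kleinian groups}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[Ra]{Ra} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

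\bibitem[Ro]{Ro} V. Rokhlin, \emph{Lectures on the entropy theory of measure-preserving transformations}, Russian Math. Surveys 22 (1967).

\bibitem[Sh]{Sh} N. Shah, \emph{Asymptotic evolution of smooth curves under geodesic flow on hyperbolic manifolds}, Duke Math. J. 148 (2009).

\end{thebibliography}

\end{document}
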